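\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\n}{\mathfrak{n}}

\begin{document}

\title{On neighborly manifolds and a problem of Perles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Perles asked for the smallest dimension $d(k,n)$ of a Euclidean space that contains a $k$-neighborly $n$-manifold. We prove that $(2k-\alpha(k))n-o(n)\le d(k,n)\le(2k-1)n+2k^3$ for fixed $k$, where $\alpha(k)$ counts the ones in the binary expansion of $k$. This answers the question asymptotically whenever $k$ is a power of two. We also show that $d(2,n)=3n+1$ if $n$ is a power of two. The lower bound comes from an equivariant family of test maps, and the upper bound from a generalization of a classical nonsingular bilinear map.
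\end{abstract}

\maketitle

\section{Introduction}

A smooth embedding $f\colon M\to\R^d$ is \emph{$k$-neighborly} if for any $k$ distinct points of $M$ there is an affine function $F$ on $\R^d$ such that $F\circ f$ is nonnegative and vanishes exactly at those points. Perles asked for the least $d=d(k,n)$ for which some $n$-manifold admits such an embedding; see~\cite{KW}. After restricting to a chart we may take $M=\R^n$, or an open ball. We prove the following.

\begin{theorem}\label{thm:upper}
For all $k,n\ge1$ we have $d(k,n)\le(2k-1)n+2k^3$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For fixed $k\ge 1$ and $n\to\infty$ we have $d(k,n)\ge(2k-\alpha(k))n-o(n)$.
\end{theorem}

Here $\alpha(k)$ is the number of ones in the binary expansion of $k$. Thus all limit points of $d(k,n)/n$ lie in the interval $[2k-\alpha(k),\,2k-1]$, whose length is at most $\log_2k$. The best upper bound we know of in the literature is $2k(k-1)n$, due to Kalai and Wigderson~\cite{KW}. For infinitely many $k$ our two bounds meet:

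\begin{corollary}\label{cor:asymptotic}
If $k$ is a power of $2$, then $d(k,n)=(2k-1)n+o(n)$. If $n$ is also a power of $2$, then $1\le d(k,n)-(2k-1)n\le 2k^3$.
\end{corollary}

For $k=2$ an explicit version of the construction gives the optimal additive constant.

\begin{theorem}\label{thm:two}
For all $n\ge1$ we have $d(2,n)\le3n+1$, with equality if $n$ is a power of~$2$.
\end{theorem}

The lower bound builds on an idea of Frick and Harrison~\cite{FH}. To find trapezoids inscribed in embeddings of $\R^n$, they use a nonsingular bilinear map to move a test configuration through an equivariant family parametrized by spheres, and they obstruct the whole family with Hopf's Borsuk--Ulam theorem for products of spheres~\cite{Hopf}. We do this with $k$ pairs of points at once. The binomial coefficients that Hopf's theorem requires to be odd are then usually even, so we prove a version of his theorem that tolerates a bounded power of $2$.

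Nonsingular bilinear maps enter the upper bound directly. Recall that a bilinear map $B$ is nonsingular if $B(x,y)\ne0$ for all nonzero $x$ and $y$. The standard example is the multiplication of polynomials, which sums a matrix along its antidiagonals. Our embeddings consist of the linear functions, $k-1$ weighted sums along each antidiagonal of a matrix of products, and one weighted trace. Earlier work is reviewed in Section~\ref{sec:context}, and Section~\ref{sec:geometry} explains what is behind the two constructions.

\section{The test function and the proof of the lower bound}\label{sec:lower}

Write $\alpha=\alpha(k)$ and $k=2^{l_1}+\dots+2^{l_\alpha}$, and let $K$ be the disjoint union of the sets $\F_2^{l_b}$ for $1\le b\le\alpha$, so that $|K|=k$. For $1\le j\le l_b$ let $W_{b,j}$ be the space of maps $u_{b,j}\colon\F_2^{j-1}\to\R^n$, and let $S(W_{b,j})$ be the sphere $\sum_a|u_{b,j}(a)|^2=2^{j-1}$. Let $S(W_0)$ be the unit sphere in the space $W_0$ of maps $v\colon K\to\R^n$. A tuple $u=(u_{b,j})$ determines $k$ points
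\[
p_a=(b,0,\dots,0)+\sum_{j=1}^{l_b}4^{-j}(-1)^{a_j}u_{b,j}(a_1,\dots,a_{j-1}),\qquad a\in\F_2^{l_b}\subset K.
\]
Put $\varepsilon=4^{-k}/2$. Given a continuous map $f\colon\R^n\to\R^d$, define on $S(W_0)\times\prod_{b,j}S(W_{b,j})$ the test function $(\Phi,\Psi)$ by
\[
\Phi(v,u)=\sum_{a\in K}\big[f(p_a+\varepsilon v(a))-f(p_a-\varepsilon v(a))\big],\qquad
\Psi(v,u)=\big(|u_{b,j}(a)|^2-1\big)_{b,j,a}.
\]
The map $\Psi$ takes values in $U=\bigoplus_{b,j}U_{b,j}$, where $U_{b,j}$ consists of the real functions on $\F_2^{j-1}$ with sum zero.

\begin{lemma}\label{lem:test}
If $(\Phi,\Psi)$ has a zero, then $f$ is not $k$-neighborly.
\end{lemma}

\begin{proof}
Let $(v,u)$ be a zero. Then all $u_{b,j}(a)$ are unit vectors. Two words of the same block that first differ in position $j$ give points at distance at least $\frac43\cdot4^{-j}$, and points from different blocks are at distance at least $\frac13$. So the closed $\varepsilon$-balls around the $p_a$ are pairwise disjoint.

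Suppose that $F$ is affine and that $F\circ f\ge0$ vanishes exactly at the $k$ points $p_a-\varepsilon v(a)$. From $\Phi(v,u)=0$ we get $\sum_aF(f(p_a+\varepsilon v(a)))=0$. Hence each $p_a+\varepsilon v(a)$ is a zero of $F\circ f$. The only zero in the ball around $p_a$ is $p_a-\varepsilon v(a)$, so $v=0$, a contradiction.
\end{proof}

The test function is equivariant for the group $G=\Z/2\times\prod_b\F_2^{l_b}$. The first factor sends $v$ to $-v$. An element $g\in\F_2^{l_b}$ acts on the coordinates of block $b$ by
\[
(gu)_{b,j}(a)=(-1)^{g_j}u_{b,j}\big(a+(g_1,\dots,g_{j-1})\big),\qquad (gv)(a)=v(a+g).
\]
Since $p_a(gu)=p_{a+g}(u)$, such an element preserves $\Phi$, whereas the first factor changes its sign. The representation $U$ has no nonzero fixed vector.

To produce a zero we need the promised variant of Hopf's theorem. We identify the real characters of $(\Z/2)^r$ with their mod $2$ Euler classes, which are the linear forms in $H^*(B(\Z/2)^r;\F_2)=\F_2[y_1,\dots,y_r]$. A bar denotes reduction mod $2$.

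\begin{lemma}\label{lem:hopf}
Let $G=(\Z/2)^r$, let $\chi$ be the character $y_1$, and let $\Omega_1,\dots,\Omega_r,U$ be real representations without nonzero fixed vectors. Let $w_1,\dots,w_r\in\Z[y_1,\dots,y_r]$ be homogeneous polynomials such that $\bar w_j$ is the mod $2$ Euler class of $\Omega_j$, and assume that $\bar w_1,\dots,\bar w_r$ is a regular sequence. Let $c,h\ge1$ and $\nu\ge 0$ be integers such that $2^\nu$ divides $c$ and
\[
y_1^h\notin(2^{\nu+1},w_1^c,\dots,w_r^c).
\]
Then for every sufficiently large power $q$ of $2$, every $G$-map
\[
\prod_{j=1}^rS(\Omega_j^{\oplus2qc})\longrightarrow\chi^{\oplus2qh}\oplus U
\]
has a zero.
\end{lemma}

The proof uses Morava $E$-theory at the prime $2$, for a formal group of height $r$ over $\F_2$. This is a $2$-periodic complex oriented cohomology theory, so a complex representation $V$ has an Euler class $e(V)$ in $\Lambda=E^0(BG)$. For a real character $\psi$ put $z_\psi=e(\psi\otimes\C)$, and write $z_i$ for $z_{y_i}$. We need two published facts.
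\begin{enumerate}
\item We have $E^1(BG)=0$ and $\Lambda=E^0[[z_1,\dots,z_r]]/([2](z_1),\dots,[2](z_r))$, where $[2]$ is the $2$-series of the formal group law. Moreover $z_{\psi+\psi'}$ is the formal sum of $z_\psi$ and $z_{\psi'}$. See \cite[Section~5]{HKR}.
\item Let $\theta(T)$ be the Weierstrass polynomial of $[2](T)$, which has degree $2^r$. Let $D$ be the quotient of $\Lambda$ by the coefficients of $\theta(T)-\prod_\psi(T-z_\psi)$; this is Drinfeld's ring of level structures. Then $D$ is a regular local ring of characteristic zero with residue field $\F_2$, and $z_1,\dots,z_r$ is a regular system of parameters. See \cite[Proposition~4.3]{Drinfeld} or \cite[Theorem~23]{Strickland}.
\end{enumerate}
Put $t=\prod_{\psi\ne0}z_\psi$. The difference of polynomials in (2) has degree less than $2^r$ and vanishes at every $z_\psi$, and $z_\psi-z_{\psi'}$ is a unit multiple of $z_{\psi+\psi'}$. By the Vandermonde determinant, a power $t^a$ therefore annihilates the kernel of $\Lambda\to D$.

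Let $\n$ be the maximal ideal of $D$. The associated graded ring of $D$ is $\F_2[y_1,\dots,y_r]$, and $z_\psi$ has initial form $\psi$ for $\psi\neq0$. Orders of elements of $D$ will be $\n$-adic orders.

\begin{proof}[Proof of Lemma~\ref{lem:hopf}]
Put $\eta_j=e(\Omega_j\otimes\C)$ and $e_j=\eta_j^{qc}$. In $D$ the initial forms $\bar w_j^{qc}$ of the $e_j$ form a regular sequence. Hence the $e_j$ form a regular sequence in $D$, and the initial ideal of $(e_1,\dots,e_r)$ is generated by the $\bar w_j^{qc}$; see~\cite{VV}. Assume that there is a $G$-map without zeros.

\smallskip
\emph{Step 1: there is a nonzero $g\in D$, independent of $q$, with $gz_1^{qh}\in(e_1,\dots,e_r)$.}
Let $M_j$ be the $\Z/2$-graded $E$-cohomology of the Borel construction of the product of the first $j$ spheres, and let $\Lambda_j=\Lambda/(e_1,\dots,e_j)$. Call a map of $\Lambda$-modules a $B$-isomorphism if $t^B$ annihilates its kernel and cokernel. The map $\Lambda_0\to M_0$ is an isomorphism.

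Suppose that $\Lambda_j\to M_j$ is a $B$-isomorphism. Since $e_{j+1}$ is not a zero divisor on $D/(e_1,\dots,e_j)$, the kernel of multiplication by $e_{j+1}$ on $\Lambda_j$ is annihilated by $t^a$. So its kernel on $M_j$ is annihilated by $t^{2B+a}$. Also $\Lambda_{j+1}\to M_j/e_{j+1}M_j$ is a $2B$-isomorphism. The Gysin sequence
\[
0\to M_j/e_{j+1}M_j\to M_{j+1}\to\ker(e_{j+1}\colon M_j\to M_j)\to0
\]
now shows that $\Lambda_{j+1}\to M_{j+1}$ is a $(3B+a)$-isomorphism. By induction $\Lambda_r\to M_r$ is a $B$-isomorphism for some $B$ independent of $q$.

A map without zeros forces the Euler class $e(U\otimes\C)z_1^{qh}$ to vanish in $M_r$. So we may take $g=t^Be(U\otimes\C)$, which is nonzero in the domain $D$.

\smallskip
\emph{Step 2: comparison with integer polynomials.}
Let $\tau\ge1$ be the order of $2$ in $D$, let $\gamma$ be the order of $g$, and let $\delta_j=\deg w_j$. Assume $q>\gamma+(\nu+1)\tau$ and put $Z=(z_1^q,\dots,z_r^q)$. We have $\eta_j\equiv w_j(z)$ modulo $\n^{\delta_j+1}$. Since $q$ is a power of $2$ and $q\ge\tau$, this gives $\eta_j^q\equiv w_j(Z)$ modulo $\n^{q\delta_j+\tau}$.

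If two elements of $\n^\delta$ agree modulo $\n^{\delta+i\tau}$ with $i\ge1$, then their squares agree modulo $\n^{2\delta+(i+1)\tau}$. As $2^\nu$ divides $c$, it follows that
\begin{equation}\label{eq:approx}
e_j\equiv w_j(Z)^c\pmod{\n^{qc\delta_j+(\nu+1)\tau}}.
\end{equation}

Let $\mu\le\nu$ be maximal with $y_1^h\in(2^\mu,w_1^c,\dots,w_r^c)$, and write $y_1^h=2^\mu H+\sum_jA_jw_j^c$ with all terms homogeneous of degree $h$. By maximality, $\bar H\notin(\bar w_1^c,\dots,\bar w_r^c)$. Substituting $Z$, and using \eqref{eq:approx} and Step 1, we obtain
\[
2^\mu gH(Z)\in(e_1,\dots,e_r)+\n^{\gamma+qh+(\nu+1)\tau}.
\]
The left side has the smaller order $\gamma+qh+\mu\tau$. Thus its initial form $\varphi\bar H^q$ lies in $(\bar w_1^{qc},\dots,\bar w_r^{qc})$, where $\varphi\ne0$ is the initial form of $2^\mu g$.

The ring $\F_2[y]$ is free over its subring of $q$-th powers, with basis the monomials whose exponents are all less than $q$. Since $\deg\varphi<q$, the form $\varphi$ is a nonempty sum of basis elements. Comparing the coefficients of one of them and taking $q$-th roots gives $\bar H\in(\bar w_1^c,\dots,\bar w_r^c)$, a contradiction.
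\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $y_0$ and $y_{b,j}$ be the coordinate characters of the group $G$ acting on the test function; $y_0$ plays the role of $y_1$ in Lemma~\ref{lem:hopf}. Let $Y_{b,j}$ be the span of $y_{b,1},\dots,y_{b,j}$. Then $W_{b,j}=\Omega_{b,j}^{\oplus n}$ and $W_0=\Omega_0^{\oplus n}$, where $\Omega_{b,j}$ is the sum of the characters in $y_{b,j}+Y_{b,j-1}$, and $\Omega_0$ is the sum, over all $b$, of the characters in $y_0+Y_{b,l_b}$. Define integer polynomials by
\[
P_{b,0}(T)=T,\qquad w_{b,j}=P_{b,j-1}(y_{b,j}),\qquad P_{b,j}=P_{b,j-1}\cdot(P_{b,j-1}+w_{b,j}),
\]
and put $w_0=\prod_bP_{b,l_b}(y_0)$. By induction $\bar P_{b,j}(T)$ is additive in $T$ and equals $\prod_{\psi\in Y_{b,j}}(T+\psi)$. So $w_{b,j}$ and $w_0$ lift the Euler classes of $\Omega_{b,j}$ and $\Omega_0$.

Each $w_{b,j}$ is monic in $y_{b,j}$ with coefficients in $\Z[w_{b,1},\dots,w_{b,j-1}]$. Hence $\Z[y_{b,j}]_{b,j}$ is free, with a basis containing $1$, over the polynomial ring $\mathcal R=\Z[w_{b,j}]_{b,j}$. Likewise $w_0\in\mathcal R[y_0]$ is monic of degree $k$. In particular the $\bar w_{b,j}$ and $\bar w_0$ form a regular sequence.

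Fix $m\ge2$, and let
\[
c=2^\nu m,\qquad i=2^\nu(m-1),\qquad h=kc+(k-\alpha)i-1.
\]
We claim that $y_0^h\notin(2^{\nu+1},w_0^c,w_{b,j}^c)$ if $\nu$ is large. Otherwise, by freeness, all coefficients of the remainder of $y_0^h$ upon division by $w_0^c$ lie in the ideal $(2^{\nu+1},w_{b,j}^c)$ of $\mathcal R$. The coefficient of $y_0^{kc-1}$ in this remainder is the coefficient of $y_0^{-1}$ in the expansion of $y_0^hw_0^{-c}$ in descending powers of $y_0$. To compute it, apply repeatedly
\[
P_{b,j}^{-a}=\sum_{s\ge0}\binom{-a}{s}w_{b,j}^s\,P_{b,j-1}^{-2a-s}.
\]
Put $a_j=2^jc+(2^j-1)i$, so that $a_0=c$, $a_{j+1}=2a_j+i$ and $\sum_ba_{l_b}=h+1$. We find that the monomial $y_0^{-1}\prod_{b,j}w_{b,j}^i$ occurs in $y_0^hw_0^{-c}$ with coefficient
\[
\Gamma=\pm\prod_b\prod_{j=0}^{l_b-1}\binom{a_j+i-1}{i}.
\]
Since $i<c$, our assumption implies that $2^{\nu+1}$ divides $\Gamma$.

By Kummer's theorem, the exponent of $2$ in $\binom{a_j+i-1}{i}$ is the number of carries in the binary addition of $a_j-1$ and $i$. The last $\nu$ digits of $i$ are zero, and the remaining digits of both numbers do not depend on $\nu$. So the exponent of $2$ in $\Gamma$ does not depend on $\nu$, and the claim follows.

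Fix such a $\nu$. Lemmas~\ref{lem:test} and~\ref{lem:hopf} show that $d(k,2qc)>2qh$ for all large powers $q$ of $2$. Since $h/c\ge2k-\alpha-k/m$, we conclude that for each $m\ge 2$ and all large $s$,
\[
d(k,2^sm)\ge(2k-\alpha-k/m)\,2^sm.
\]
Finally, $d(k,n)$ is nondecreasing in $n$. Given $m_0\ge 2$, every large $n$ satisfies $2^sm\le n<2^s(m+1)$ for some $m_0\le m<2m_0$ and some large $s$. Letting $m_0\to\infty$ completes the proof.
\end{proof}

\section{The embedding and the proofs of the upper bounds}\label{sec:upper}

Put $\kappa=k-1$. Let $A$ be the space of real polynomials in $x_1,\dots,x_n$ of degree at most $2k$ without constant term. We make $A$ an algebra by discarding all terms of degree greater than $2k$. Thus $A^j$ is spanned by the monomials of degree between $j$ and $2k$.

\begin{definition}
A linear functional $L\colon A^2\to\R$ is \emph{admissible} if there is a subspace $I\subset A$ of codimension $\kappa$, containing $A^k$, such that $L(p^2)\ge0$ and $L(gp^2)=0$ for all $p\in I$ and $g\in A$.
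\end{definition}

Since Grassmannians are compact, the admissible functionals form a closed cone. They detect the failure of neighborliness near the origin:

\begin{lemma}\label{lem:local}
Let $g_1,\dots,g_m\in A^2$, and suppose that no nonzero admissible functional vanishes on all $g_i$. Then $x\mapsto(x,g_1(x),\dots,g_m(x))$ is a $k$-neighborly embedding of a small ball around the origin into $\R^{n+m}$.
\end{lemma}

\begin{proof}
Let $V$ be the span of $1$, the $x_l$ and the $g_i$. Suppose that for a sequence of radii $\delta\to0$ the open ball $B_\delta$ contains a $k$-point set $X_\delta$ that is not the zero set in $B_\delta$ of any $F\in V$ with $F\ge0$ on $B_\delta$.

Let $\mathcal W$ be the space of polynomials of degree at most $6k$. Let $\mathcal N_\delta\subset\mathcal W$ be the convex cone of those that are nonnegative on $B_\delta$ and vanish on $X_\delta$. By assumption $\prod_{a\in X_\delta}|x-a|^2$ does not lie in the convex cone $V-\mathcal N_\delta$. This cone is therefore contained in a half-space. So there is a functional $L_\delta$ on $\mathcal W$ of norm one that vanishes on $V$ and is nonnegative on $\mathcal N_\delta$.

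Let $I_\delta$ be the space of polynomials of degree at most $2k$ that vanish on $X_\delta$; it has codimension $k$. After passing to a subsequence, $L_\delta\to L\ne0$ and $I_\delta\to I$. As $X_\delta$ shrinks to the origin, $I$ is contained in $A$, where it has codimension $\kappa$. Also $I$ contains every monomial of degree between $k$ and $2k$: replacing $k$ of its factors $x_l$ by $x_l-a_l$, one for each $a\in X_\delta$, gives elements of $I_\delta$ that converge to it.

Let $p\in I$ be the limit of $p_\delta\in I_\delta$, and let $g$ be a monomial of degree between $1$ and $2k$. For $\delta\le1$ the polynomials $p_\delta^2$ and $(\delta\pm g)p_\delta^2$ lie in $\mathcal N_\delta$. In the limit, $L(p^2)\ge0$ and $L(gp^2)=0$. By polarization $L(gpp')=0$ for all $p,p'\in I$, so $L$ vanishes on all monomials of degree greater than $2k$. It also vanishes on $V$. Hence $L$ restricts to a nonzero admissible functional on $A^2$ that vanishes on the $g_i$, a contradiction.
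\end{proof}

We will take the $g_i$ to be combinations of products $u_iu_j$ of generic elements of $A$. The next lemma says that a triangle of such products already determines whether an admissible functional is zero.

\begin{lemma}\label{lem:triangle}
Let $N=n+k^2$. There are $u_1,\dots,u_{2N}\in A$ such that the only admissible $L$ with
\begin{equation}\label{eq:triangle}
L(u_iu_j)=0\qquad\text{whenever } i+j\le2N+1
\end{equation}
is $L=0$.
\end{lemma}

\begin{proof}
We count dimensions of semialgebraic sets. Let $L\ne0$ be admissible, with subspace $I$. The radical of the bilinear form $L(pp')$ is an ideal of $A$. Let $\pi\colon A\to Q$ be the quotient map, let $\beta$ be the induced nondegenerate form on $Q$, and let $R=\dim Q$, so that $1\le R\le\dim A$. The subspace $\pi(I)$ has codimension $c\le\kappa$, and $\beta$ is positive semidefinite on it. Hence every subspace on which $\beta$ vanishes identically has dimension at most $\kappa$.

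Identify $Q$ with $\R^R$ so that $\beta$ is diagonal with entries $\pm1$; there are finitely many such forms. The multiplication of $Q$ is determined by the symmetric trilinear form $\beta(\xi\xi',\xi'')$. This form vanishes when two of its arguments lie in $\pi(I)$, so it is determined by its values with two arguments in a complement of $\pi(I)$. There are thus at most $Rc$ parameters for $\pi(I)$ and at most $Rc(c+1)/2$ further parameters for the multiplication. Given the multiplication, $\pi$ is determined by the $n$ vectors $\pi(x_l)$. So for each $R$ the pairs $(\pi,\beta)$ that occur form a semialgebraic set of dimension at most
\[
R\big(n+\kappa+\kappa(\kappa+1)/2\big)<R(N-\kappa).
\]

Now fix $(\pi,\beta)$. We show that the tuples $(u_1,\dots,u_{2N})$ satisfying \eqref{eq:triangle} have codimension at least $R(N-\kappa)$. For $j\le N$ let $Q_j$ be the span of $\pi(u_1),\dots,\pi(u_j)$, and let $Q_0=0$. The form $\beta$ vanishes on $Q_N$, so $\dim Q_N\le\kappa$. Hence $Q_j=Q_{j-1}$ for at least $N-\kappa$ indices $j\le N$.

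Fix the dimensions of the $Q_j$ and choose $u_1,u_2,\dots$ in order. For each index with $Q_j=Q_{j-1}$, the condition $\pi(u_j)\in Q_{j-1}$ has codimension $R-\dim Q_j$. The later condition $\pi(u_{2N+1-j})\perp Q_j$ has codimension $\dim Q_j$. Each such index therefore contributes $R$, as required.

Taking the union over all $(\pi,\beta)$, the tuples for which some admissible $L\neq0$ satisfies \eqref{eq:triangle} form a set of positive codimension.
\end{proof}

The triangle contains about $N^2$ distinct products. The following lemma compresses them to $2\kappa N+1$ linear combinations. Entries with an index outside the matrix are read as zero.

\begin{lemma}\label{lem:matrix}
Let $2\le S\le2T$ be integers and let $C\ge1$. There is $\omega>1$ such that a real symmetric $T\times T$ matrix $M$ with at most $\kappa$ negative eigenvalues is zero as soon as
\begin{enumerate}
\item[(i)] $\sum_{i\le s/2}i^aM_{i,s-i}=0$ for $2\le s\le S$ and $0\le a<\kappa$;
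\item[(ii)] $\sum_i\omega^{(2T-2i)^2}M_{ii}=0$;
\item[(iii)] either $\max_{i,j}|M_{ij}|\le C\max_{i+j\le S}|M_{ij}|$, or $S=2T-1$ and $M_{TT}\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there are nonzero counterexamples $M=M(\omega)$ for a sequence $\omega\to\infty$. Put $Y(\omega)_{ij}=\omega^{(2T-i-j)^2}M_{ij}$, and scale $M$ so that the largest entry of $Y(\omega)$ has absolute value one. After passing to a subsequence, the same alternative of (iii) holds throughout and $Y(\omega)\to Y\ne0$. The matrix $Y$ satisfies (i), and it has trace zero by (ii).

Let $Y^{(s)}$ be obtained from $Y$ by keeping only the antidiagonal $i+j=s$. It is the limit of the matrices with entries
\[
\omega^{-(i+j-s)^2}Y(\omega)_{ij}=\omega^{(2T-s)(2T+s-2i-2j)}M_{ij}.
\]
These are congruent to $M$ by diagonal matrices, so $Y^{(s)}$ has at most $\kappa$ negative eigenvalues.

Suppose that $s\le S$ and $Y^{(s)}\ne0$. By (i) and the Vandermonde determinant, at least $\kappa+1$ of the entries $Y_{i,s-i}$ with $i\le s/2$ are nonzero. Each of them with $i<s/2$ contributes a negative eigenvalue to $Y^{(s)}$. So $s$ is even, exactly $\kappa$ of these entries have $i<s/2$, and the diagonal entry $Y_{s/2,s/2}$ is positive.

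Now let $s>S$. Under the first alternative of (iii), the entries of $Y(\omega)$ with $i+j=s$ have absolute value at most $C/\omega$, so $Y^{(s)}=0$. Under the second, $Y^{(s)}$ consists of the single entry $Y_{TT}\ge0$.

In all cases, every nonzero antidiagonal of $Y$ has a positive diagonal entry. Hence $Y$ has positive trace, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $u_1,\dots,u_{2N}$ from Lemma~\ref{lem:triangle}, and put $T=2N$ and $S=2N+1$. For admissible $L$, the matrix $M_L=(L(u_iu_j))_{i,j\le T}$ has at most $\kappa$ negative eigenvalues. The admissible functionals of norm one form a compact set, and none of them satisfies \eqref{eq:triangle}. So there is a constant $C$ such that every $M_L$ satisfies the first alternative of (iii).

Let $\omega$ be given by Lemma~\ref{lem:matrix}, and consider the $2\kappa N+1$ elements
\begin{equation}\label{eq:functions}
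\sum_{i\le s/2}i^au_iu_{s-i}\quad(2\le s\le S,\ 0\le a<\kappa)\qquad\text{and}\qquad\sum_{i=1}^T\omega^{(2T-2i)^2}u_i^2
\end{equation}
of $A^2$. If an admissible $L$ vanishes on them, then $M_L=0$ by Lemma~\ref{lem:matrix}, and so $L=0$ by Lemma~\ref{lem:triangle}. Lemma~\ref{lem:local} gives
\[
d(k,n)\le n+2(k-1)(n+k^2)+1\le(2k-1)n+2k^3.\qedhere
\]
\end{proof}

For $k=2$ the generic elements can be replaced by explicit ones.

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:two}]
Let $T=n+1$ and $S=2n+1$, and put $u_l=x_l$ for $l\le n$ and $u_{n+1}=|x|^2$. With $u_j=0$ for $j>T$, the list \eqref{eq:functions} has $2n+1$ elements. By Lemma~\ref{lem:local} it suffices to show that an admissible $L$ that vanishes on them is zero.

Since $|x|^2\in A^2\subset I$, we have $L(|x|^4)\ge0$. So $M_L$ satisfies the second alternative of (iii), and $M_L=0$. Thus $L$ vanishes on all quadratic forms, on all $x_l|x|^2$, and on $|x|^4$.

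These conditions are invariant under orthogonal changes of coordinates, so we may assume that $I$ is spanned by $x_2,\dots,x_n$ and $A^2$. For $l\ge2$ we have $L(x_l^2)=0$, and the Cauchy--Schwarz inequality on $I$ gives $L(x_lp)=0$ for all $p\in A^2$. The only remaining monomials are $x_1^3$ and $x_1^4$. For these, $L(x_1^3)=L(x_1|x|^2)=0$ and $L(x_1^4)=L(|x|^4)=0$.
\end{proof}

\section{Context and history: neighborly embeddings}\label{sec:context}

Perles's question is the analogue for manifolds of the existence of neighborly polytopes. Two cases are classical:
\begin{enumerate}
\item $d(k,1)=2k$, attained by the moment curve $t\mapsto(t,t^2,\dots,t^{2k})$;
\item $d(1,n)=n+1$, attained by the sphere.
\end{enumerate}
In general a dimension count gives a lower bound of about $k(n+1)$. Kalai and Wigderson~\cite{KW} proved $d(k,n)\le2k(k-1)n$ for $k\ge2$. Leroux and Rademacher~\cite{LR} studied a relaxation in which only generic point sets need to be in neighborly position, and they remark that improving the bounds for Perles's problem itself appears difficult.

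The first topological lower bound is due to Vassiliev~\cite{Vassiliev}. For embeddings that remain $k$-neighborly under small perturbations he proved
\begin{equation}\label{eq:vassiliev}
d\ge(2k-\alpha(k))n+\alpha(k)\qquad\text{if $n$ is a power of $2$}.
\end{equation}
The stability assumption can be removed with known results on regular maps. A continuous map $\R^n\to\R^m$ is \emph{$j$-regular} if it sends any $j$ distinct points to linearly independent vectors.

\begin{lemma}\label{lem:regular}
If $f\colon\R^n\to\R^d$ is $k$-neighborly, then $(f,1)\colon\R^n\to\R^{d+1}$ is $(2k+1)$-regular.
\end{lemma}

\begin{proof}
Suppose that the images of $2k+1$ points satisfy a nontrivial affine relation. We may assume that at most $k$ coefficients are negative; at least one is positive. Choose $k$ points that include those with a negative coefficient and avoid those with a positive one. The corresponding function $F$ is positive on the relation, which is absurd.
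\end{proof}

Chisholm~\cite{Chisholm} showed that for $n$ a power of $2$, a $j$-regular map $\R^n\to\R^m$ requires $m\ge n(j-\alpha(j))+\alpha(j)$. With $j=2k+1$ this gives \eqref{eq:vassiliev} for all $k$-neighborly embeddings. Together with Theorems~\ref{thm:upper} and~\ref{thm:lower}, this proves Corollary~\ref{cor:asymptotic}, and it supplies the equality in Theorem~\ref{thm:two}. In particular, Vassiliev's bound is sharp for $k=2$, and it is sharp up to an additive constant for every $k$ that is a power of $2$.

For $n=2^t+e$ with $0\le e<2^t$, Lemma~\ref{lem:regular} and the theorem of Blagojevi\'c, Cohen, Crabb, L\"uck, and Ziegler \cite[Theorem~6.16]{BCCLZ} give
\[
d(k,n)\ge2^t(2k-\alpha(k))+(e+1)\alpha(k).
\]
When $n+1$ is a power of $2$, this is only $k(n+1)$. Theorem~\ref{thm:lower} shows that to first order there is no such loss between consecutive powers of $2$.

\section{The geometry behind the constructions}\label{sec:geometry}

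With the centers $p_a$ held fixed, $\Phi$ is an odd map on a sphere of dimension $kn-1$, and the Borsuk--Ulam theorem gives $d\ge kn$. The other half of the lower bound comes from moving the centers in an equivariant family, which is the principle of~\cite{FH}. There the family is generated by a nonsingular bilinear map, so its dimension is limited by the Hurwitz--Radon function. Here the group permutes the centers, which allows spheres of full dimension. The nested configurations of centers are the familiar ones from the cohomology of configuration spaces; see~\cite{Vassiliev,BCCLZ}.

The price is that $\Gamma$ is usually even, so that Hopf's argument in mod $2$ cohomology does not apply. In the ring $D$, a factor of $2$ costs only a bounded amount of filtration. The use of complex oriented theories to detect even binomial coefficients goes back to work on immersions of projective spaces by Astey~\cite{Astey}, Davis~\cite{Davis}, and Song and Wilson~\cite{SW}.

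For the upper bound, shrinking the domain turns configurations of points into functionals supported at the origin. Buczy\'nski, Januszkiewicz, Jelisiejew, and Micha{\l}ek~\cite{BJJM} used such a degeneration to construct regular maps. A generic projection then suffices for regularity, but it does not preserve supporting hyperplanes. The antidiagonal sums in \eqref{eq:functions} take its place. For $k=2$ they are, up to the coefficients of the squares, the components of polynomial multiplication.

Placing Vandermonde conditions on diagonals or antidiagonals to control rank or signature is a device of Cubitt, Montanaro, and Winter~\cite{CMW} and of Chen et al.~\cite{Chen}. In~\cite{Chen} the main diagonal is set to zero entry by entry, which here would cost about $n$ more dimensions. The log-convex weights in Lemma~\ref{lem:matrix} replace all of these conditions by one. Lemma~\ref{lem:triangle} saves a factor of two, since only half of the antidiagonals of $M_L$ are needed.

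Several questions remain open. If $k$ is not a power of $2$, we do not know whether $d(k,n)/n$ converges; for $k=3$ its limit points lie between $4$ and $5$. Our bounds are aimed at $n$ large compared with $k$: the term $2k^3$ is negligible only for $k=o(\sqrt n)$, and the error in Theorem~\ref{thm:lower} is not uniform in $k$. Finally, our embeddings are local, so they do not address the variant in~\cite{Vassiliev} that asks for one dimension serving all connected $n$-manifolds.

\end{document}
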